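\documentclass{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\Cd}{\mathcal{C}^\dagger}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\dep}{\operatorname{depth}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\numberwithin{equation}{section}

\title{Folds and the Gromov boundary of the fine curve graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The \emph{fine curve graph} of a surface is a hyperbolic graph introduced by Bowden, Hensel and Webb in order to study groups of diffeomorphisms and homeomorphisms. Jia and Long asked whether its Gromov boundary is a manifold modeled on the Hilbert space $\ell^2$. We show that the boundary is homeomorphic to $\ell^2$ itself, for every non-sporadic orientable surface of finite type as well as for the torus and the once-punctured torus. We also show that it is linearly locally contractible in every visual metric. The proof produces continuous families of boundary points by folding curves back and forth around nested inessential disks.
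\end{abstract}

\maketitle

\section{Introduction}

The \emph{fine curve graph} $\Cd(S)$ of a surface $S$ has one vertex for each essential simple closed curve, rather than for each isotopy class, and its edges record disjointness. Bowden--Hensel--Webb \cite{BHW} proved that it is hyperbolic when $S$ is closed of positive genus, and used it to construct unbounded quasimorphisms on $\operatorname{Diff}_0(S)$ and $\operatorname{Homeo}_0(S)$. It serves the homeomorphism group much as the curve graph $\C(S)$ serves the mapping class group.

A good deal is known about the topology of the Gromov boundary $\partial\C(S)$. It is the space of ending laminations, by Klarreich \cite{Kla}. Gabai showed that it is finite dimensional, that it is path connected and locally path connected outside the sporadic cases, and that it is a N\"obeling space when $S$ is a punctured sphere \cite{Gab09,Gab14}. The study of $\partial\Cd(S)$ is more recent. Bowden--Hensel--Webb \cite{BHW2} constructed boundary points from foliations. For closed surfaces, Long--Tan \cite{LT} proved that $\partial\Cd(S)$ is non-compact in genus at least two, and that it is path connected and linearly connected in genus at least three. Jia--Long \cite{JL} found compact subsets of arbitrarily large dimension in it, which led them to the following question.

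\begin{quest}[{\cite[Question 1.7]{JL}}]\label{quest:JL}
Suppose that $S$ is non-sporadic or is a torus with one boundary component. Is $\partial\Cd(S)$ an $\ell^2$-manifold?
\end{quest}

We show that it is, and we identify the manifold. Throughout the paper $S$ is a connected orientable surface of genus $g$ with $n$ punctures, where
\begin{equation}\label{eqn:surfaces}
g\ge 1,\qquad\text{or}\qquad g=0\text{ and }n\ge5 .
\end{equation}
These are the non-sporadic surfaces (those with $3g-3+n\ge 2$), the torus, and the once-punctured torus. A compact surface has the same fine curve graph as its interior, so all the surfaces in Question \ref{quest:JL} are covered.

\begin{thm}\label{thm:main}
The Gromov boundary $\partial\Cd(S)$ is homeomorphic to the separable Hilbert space $\ell^2$.
\end{thm}

In particular the boundary is contractible, and its topology does not depend on $S$. Both statements fail for curve graphs. For instance, the curve graph of the torus has totally disconnected boundary.

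The main step is a quantitative extension theorem.

\begin{thm}\label{thm:extension}
For every visual metric on $\partial\Cd(S)$ there is a constant $L$ with the following property. If $Y$ is a non-empty closed subset of a separable metrizable space $Z$, then every continuous map $f\colon Y\to\partial\Cd(S)$ has a continuous extension $\bar f\colon Z\to\partial\Cd(S)$ with
\[\diam \bar f(Z)\le L\diam f(Y).\]
\end{thm}

The case $(Z,Y)=([0,1],\{0,1\})$ is linear connectivity, so this recovers the theorem of Long--Tan and removes their restrictions on $S$. Taking $(Z,Y)=(B\times[0,1],B\times\{0,1\})$ for a ball $B$ of radius $r$, we see that $B$ contracts inside the concentric ball of radius $2Lr$.

Our approach is loosely inspired by the fold-back construction which Chen--Rasmussen \cite{CR} use to build $2$-filling rays on infinite type surfaces; a related construction appears in work of Bavard \cite{Bav}. Chen--Rasmussen repeatedly replace a loop $\gamma$ by a loop of the form $\gamma\cdot\ell\cdot\bar\gamma$. The resulting strands run along both sides of finitely many prescribed rays issuing from a puncture, and this confines every ray that avoids them. We use none of their theorems, but our folds have a similar confining effect. Since curves in $\Cd(S)$ are not taken up to isotopy, folding back can be performed by a \emph{flow}. We fold around a disk containing finitely many prescribed arcs issuing from a point $p$, which we call \emph{fingers}. A geodesic in $\Cd(S)$ from the base vertex to a heavily folded curve is then forced to visit a curve that misses the fingers.

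It matters that we fold around \emph{inessential} curves. Folds around disjoint essential curves also commute, but they are parameterized by the fine curve complex, which has the homotopy type of the curve complex \cite{DHNS} and so is in general not contractible. For fingers there is no such obstruction. A family of fingers lies in a disk as soon as every \emph{pair} of them does, and we show that fingers aimed at nearby boundary points satisfy this pairwise condition. For this reason our constants do not depend on the dimension of the parameter space.

\subsection{Organization of the paper}
Section \ref{sec:background} fixes notation and states the results that we quote. Folds are introduced in Section \ref{sec:folds} and fingers in Section \ref{sec:fingers}. In Section \ref{sec:families} we combine them to map simplicial complexes to the boundary with control. We deduce Theorem \ref{thm:extension} in Section \ref{sec:extension} and Theorem \ref{thm:main} in Section \ref{sec:discrete}. Some questions are collected in Section \ref{sec:open}. Hyperbolicity of $\Cd(S)$ is proved in \cite{BHW} for closed surfaces, and the appendix (Section \ref{sec:appendix}) gives a proof for all the surfaces in \eqref{eqn:surfaces}.

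\section{Background on curves and boundaries}\label{sec:background}

Let $\bar S$ be the closed surface obtained by filling in the punctures of $S$, and fix a PL structure on it. A simple closed curve in $S$ is \emph{essential} if it does not bound a disk in $\bar S$ containing at most one puncture. From now on a \emph{curve} is an essential, topologically embedded, simple closed curve. We use the standard facts on tameness and isotopy of curves freely; see \cite{Eps}.

The vertices of $X=\Cd(S)$ are the curves, and two curves are adjacent if they are disjoint. If $g=1$ and $n\le 1$, we also join two curves that meet in a single point and cross there. The other usual conventions (smooth curves only, or allowing the single point to be a tangency) give quasi-isometric graphs. Homeomorphisms of $S$ act on $X$ by isometries of the path metric $d$. For a subset $Y\subset\bar S$ we write
\[X(Y)=\{\text{curves disjoint from }Y\}.\]

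A curve lying in a thin annular neighborhood of a curve $a$ has distance at most $2$ from $a$. It follows that isotopic curves lie in the same component of $X$. Since $\C(S)$ is connected, so is $X$. It also follows that some countable set of curves is $2$-dense in $X$. The graph $X$ is hyperbolic, by \cite[Theorem 3.8]{BHW} for closed $S$ and by Theorem \ref{thm:hyperbolic} in general.

We refer to \cite{BH,Vai} for hyperbolic spaces. The Gromov product of vertices is
\[(x,y)_w=\tfrac12\big(d(w,x)+d(w,y)-d(x,y)\big).\]
It is extended to $x,y\in\partial X$ by taking the infimum of the lower limits along representing sequences. It is non-negative, it is $1$-Lipschitz in each argument that is a vertex, and $(x,y)_w\le d(w,x)$ if $x$ is a vertex. We write $[x,y]$ for the vertex set of a geodesic. Fix an integer $\delta\ge1$ for which the following hold.
\begin{enumerate}
\item[(H1)] For vertices or boundary points $x_0,\dots,x_k$,
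\[(x_0,x_k)_w\ge\min_i\,(x_i,x_{i+1})_w-\delta\lceil\log_2k\rceil .\]
\item[(H2)] For vertices, $(x,y)_w\le d(w,[x,y])\le (x,y)_w+\delta$.
\item[(H3)] If $x'\in[w,x]$ and $y'\in[w,y]$ satisfy $d(w,x')=d(w,y')\le(x,y)_w$, then $d(x',y')\le\delta$. In particular, geodesic triangles are $\delta$-slim.
\end{enumerate}

Choose a point $p\in\bar S$, and \emph{take $p$ to be a puncture if $S$ has any}. Put $S_p=S\cup\{p\}$. By a \emph{disk} we will mean a closed disk in $S_p$, unless we say otherwise. No curve is contained in a disk. Since $S_p$ is not a sphere, a null-homotopic simple closed curve in $S_p$ bounds exactly one disk.

Fix a base curve $o$ that misses $p$. A \emph{visual metric} is a metric $d_\infty$ on $\partial X$ such that
\begin{equation}\label{eqn:visual}
\lambda^{-1}e^{-\epsilon(\xi,\zeta)_o}\le d_\infty(\xi,\zeta)\le\lambda e^{-\epsilon(\xi,\zeta)_o}
\end{equation}
for some $\lambda\ge1$ and $\epsilon>0$. Changing $o$ only affects $\lambda$. Visual metrics exist, induce the topology of $\partial X$, and are complete \cite[Section 5]{Vai}. We fix one.

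The next lemma is known; for the last assertion compare \cite[Proposition 6.4]{LT}.

\begin{lemma}\label{lem:basic}
The space $\partial X$ is non-empty and separable. If homeomorphisms $h_k$ of $S$ converge to a homeomorphism $h$ uniformly on compact sets, then $h_k\eta\to h\eta$ for every $\eta\in\partial X$.
\end{lemma}
\begin{proof}
The natural map $X\to\C(S)$ is equivariant and $1$-Lipschitz. A (pseudo-)Anosov homeomorphism has quasi-geodesic orbits in $\C(S)$ by \cite{MM1}, and therefore also in $X$. So $\partial X\ne\emptyset$. For each $y$ in a countable $2$-dense set of curves and each integer $m$, choose a point $\xi\in\partial X$ with $(\xi,y)_o\ge m$ if there is one. The chosen points are dense by (H1).

Given $\eta$ and $R$, choose a curve $y$ with $(y,\eta)_o\ge R$. For large $k$ we have $d(h_ky,hy)\le2$ and $d(h_ko,ho)\le 2$. Hence $(hy,h_k\eta)_{ho}\ge R-4$, and so $(h\eta,h_k\eta)_{ho}\ge R-4-\delta$.
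\end{proof}

Finally we recall how to recognize Hilbert space. A family of subsets of a space is \emph{discrete} if every point has a neighborhood meeting at most one member. Given an open cover $\mathcal U$, two maps $f$ and $F$ are \emph{$\mathcal U$-close} if for every $x$ some member of $\mathcal U$ contains both $f(x)$ and $F(x)$. Let $I=[0,1]$.

\begin{thm}[Toru\'nczyk \cite{Tor}]\label{thm:torunczyk}
Let $W$ be a separable, completely metrizable absolute retract. Suppose that for every open cover $\mathcal U$ of $W$, every continuous map $f\colon\bigsqcup_{k\ge1}I^k\to W$ is $\mathcal U$-close to a continuous map $F$ for which the family $\{F(I^k)\}_{k\ge1}$ is discrete. Then $W$ is homeomorphic to $\ell^2$.
\end{thm}

\section{Folds}\label{sec:folds}

In this section we define folds and use them to prove two facts about curves that avoid an arc.

\begin{defn}
Let $A\subset S$ be a closed annulus with coordinates $(\theta,r)\in\R/\Z\times[-1,1]$. The \emph{fold} in $A$ is the flow given by
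\[\varphi_A^t(\theta,r)=\big(\theta+t(1-|r|),\,r\big)\]
on $A$ and by the identity elsewhere. The \emph{core} of $A$ is $\R/\Z\times\{0\}$. We call $A$ a \emph{collar} of a disk $D$ if $A\cap D=\partial D=\R/\Z\times\{-1\}$.
\end{defn}

The image under $\varphi_A^t$ of an arc running straight through $A$ goes $t$ times around $A$, turns, and retraces its route. We only keep track of one half of this trip. Put $A^+=\R/\Z\times[0,1]$. A \emph{crossing arc} is an arc which joins the two boundary circles of $A^+$ and otherwise lies in the interior of $A^+$. A curve \emph{crosses} $A^+$ if it contains a crossing arc.

The following lemma is an elementary version of the Lipschitz property of the annular projections of Masur--Minsky \cite{MM2}.

\begin{lemma}\label{lem:trap}
Let $A$ be an annulus as above.
\begin{enumerate}
\item Given curves $a,b$ and an integer $k\ge0$, there is a number $T$ with the following property. If $t\ge T$ and $h$ is a homeomorphism of $S$ which agrees with $\varphi_A^t$ on $A$, then every path of length at most $k$ from $a$ to $hb$ has a vertex that does not cross $A^+$. If $a=b$ we may take $T=2k+3$.
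\item If $A$ is a collar of a disk $D$, then a curve that does not cross $A^+$ lies in $X(D)$.
\item If the core $c$ of $A$ is essential, then a curve that does not cross $A^+$ is within distance $2$ of $c$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Lift a crossing arc $\gamma$ to $\R\times[0,1]$, and let $w(\gamma)$ be the first coordinate of its endpoint at $r=0$ minus that of its endpoint at $r=1$. If $|w(\gamma)-w(\gamma')|>2$, then the endpoints of the lift of $\gamma$ are linked with those of at least two lifts of $\gamma'$. The interiors of $\gamma$ and $\gamma'$ then meet at least twice. Distinct crossing arcs of one curve have disjoint interiors, and adjacent curves meet at most once. So $|w(\gamma)-w(\gamma')|\le2$ whenever $\gamma,\gamma'$ lie on equal or adjacent curves.

As $h$ preserves $A^+$, there is nothing to prove unless $a$ and $b$ contain crossing arcs $\gamma_a$ and $\gamma_b$. We take these to be equal if $a=b$. The curve $hb$ contains the crossing arc $h\gamma_b$, and $w(h\gamma_b)=w(\gamma_b)+t$. If every vertex of the path crosses $A^+$, then $|w(\gamma_b)+t-w(\gamma_a)|\le2k+2$. Thus $T=2k+3+|w(\gamma_a)-w(\gamma_b)|$ works.

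(2) A curve is not contained in the disk $D\cup A$. If it meets $D$, it must therefore cross $A^+$.

(3) Suppose that $a$ does not cross $A^+$. Then no component of the compact set $a\cap A^+$ meets both boundary circles. Hence $(a\cap A^+)\cup\partial A^+$ is a union of two disjoint compact sets, each containing one boundary circle. Take a function on $A^+$, smooth in the given coordinates, which is $0$ on one of these sets and $1$ on the other. An intermediate regular level set has a component parallel to $c$, and this component misses both $a$ and $c$.
\end{proof}

\begin{lemma}\label{lem:convex}
Let $\beta\subset S_p$ be a PL arc or a point, and let $a,b\in X(\beta)$. Then every vertex of $[a,b]$ is within distance $\delta$ of $X(\beta)$.
\end{lemma}
\begin{proof}
Choose a disk $D\supset\beta$ with a collar $A$ so that $D\cup A$ misses $a\cup b$. Then $h=\varphi_A^{2\delta+3}$ fixes $a$ and $b$. For $y\in[a,b]$ we get $d(y,hy)\le\delta$ from (H3). By Lemma \ref{lem:trap}, $[y,hy]$ contains a vertex of $X(D)\subset X(\beta)$.
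\end{proof}

The next lemma is the basic estimate of the paper.

\begin{lemma}\label{lem:twoarcs}
There is a constant $C_1\ge0$ with the following property. Let $c$ be a PL curve which is the concatenation of two arcs $\beta$ and $\beta'$. Then $(a,a')_c\le C_1$ for all $a\in X(\beta)$ and $a'\in X(\beta')$.
\end{lemma}
\begin{proof}
Let $M=\lfloor(a,a')_c\rfloor$, and let $y$ be the vertex of $[c,a]$ at distance $M$ from $c$. We will show that a fold around $c$ barely moves $y$, and that this bounds $M$.

A disjoint parallel copy $c_0$ of $c$ lies in $X(\beta)\cap X(\beta')$. Every vertex of $[c,a]$ is within $\delta+1$ of $[c_0,a]$, and so within $2\delta+1$ of $X(\beta)$ by Lemma \ref{lem:convex}. The same holds for $[c,a']$ and $X(\beta')$. By (H3), $y$ is within $\delta$ of $[c,a']$. Hence there are curves $u\in X(\beta)$ and $u'\in X(\beta')$ within distance $3\delta+1$ of $y$.

The curves $u$ and $u'$ miss neighborhoods of $\beta$ and $\beta'$ respectively. So we can choose a thin annulus $A$ with core $c$, and coordinates in which $\beta=[-\frac14,\frac14]\times\{0\}$, such that
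\[u\text{ misses }B=[-\tfrac13,\tfrac13]\times[-1,1],\qquad u'\text{ misses }B'=[\tfrac16,\tfrac56]\times[-1,1].\]
Let $\chi\colon\R/\Z\to[0,1]$ be a $6$-Lipschitz function which equals $1$ on $[-\frac16,\frac16]$ and vanishes outside $[-\frac13,\frac13]$. The formula
\[h(\theta,r)=\big(\theta+\tfrac17\chi(\theta)(1-|r|),\,r\big)\]
defines a homeomorphism of $S$ supported in $B$. It agrees with $\psi=\varphi_A^{1/7}$ outside $B'$, so $h'=h^{-1}\psi$ is supported in $B'$. Thus $h$ fixes $u$ and $h'$ fixes $u'$, and
\[d(y,\psi y)\le d(y,hy)+d(y,h'y)\le12\delta+4 .\]

Since $\psi$ preserves $c$, it follows that $(\psi^iy,\psi^{i+1}y)_c\ge M-6\delta-2$ for all $i$. Put $m=7(4M+3)$, so that $\psi^m=\varphi_A^{4M+3}$. The geodesic $[y,\psi^my]$ has length at most $2M$, and therefore passes within distance $2$ of $c$ by Lemma \ref{lem:trap}. Now (H2) and (H1) give
\[2\ge(y,\psi^my)_c\ge M-6\delta-2-\delta\lceil\log_2(28M+21)\rceil .\]
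This bounds $M$ in terms of $\delta$.
\end{proof}

\section{Fingers}\label{sec:fingers}

In this section we show that a direction in $X$ can be recorded, to any prescribed accuracy, by an arc issuing from $p$. We then show that the arcs recording nearby directions lie in a common disk.

\begin{defn}
A \emph{based graph} is a finite connected PL graph in $S_p$ containing $p$. It is \emph{small} if its fundamental group has trivial image in $\pi_1(S_p)$, and \emph{large} otherwise. A \emph{finger} is a PL arc in $S_p$ with one endpoint at $p$, or the set $\{p\}$. A \emph{loop} is a large based graph homeomorphic to a circle. The \emph{depth} of a set $Y\subset S_p$ is
\[\dep(Y)=d(o,X(Y)).\]
\end{defn}

Whenever finitely many based graphs are given, we subdivide so that they are subcomplexes of one simplicial graph.

Any non-empty finite set of pairwise disjoint curves missing $p$ is disjoint from some loop. Indeed, the component of their complement in $S_p$ which contains $p$ also contains a PL curve parallel to one of them. This curve is not null-homotopic in $S_p$, and it can be isotoped within the component so as to pass through $p$.

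\begin{lemma}\label{lem:topology}\
\begin{enumerate}
\item If $\Gamma_1,\dots,\Gamma_k$ are based graphs and every $\Gamma_i\cup\Gamma_j$ is small, then $\Gamma_1\cup\dots\cup\Gamma_k$ is small.
\item Any regular neighborhood $N$ of a small graph is contained in a disk bounded by a component of $\partial N$.
\item Let $\Gamma$ be small, and let $\beta$ be a PL arc meeting $\Gamma$ exactly in its endpoints such that $\Gamma\cup\beta$ is large. Given neighborhoods $U$ of $\Gamma$ and $U'$ of $\beta$, there is a PL curve in $X(\Gamma\cup\beta)$ which is the concatenation of an arc in $U$ and an arc in $U'$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Fix a lift $\tilde p$ of $p$ to the universal cover of $S_p$. Each inclusion $\Gamma_i\to S_p$ has a unique lift sending $p$ to $\tilde p$. The lifts of $\Gamma_i$ and $\Gamma_j$ agree on $\Gamma_i\cap\Gamma_j$, because both are restrictions of the lift of $\Gamma_i\cup\Gamma_j$. Together they lift the whole union.

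(2) The universal cover is a plane and $N$ lifts to it, so $N$ is planar. Each component of $\partial N$ is null-homotopic and hence bounds a disk. If none of these disks contained $N$, then $S_p$ would be a sphere.

(3) Choose a regular neighborhood $N\subset U$ of $\Gamma$ meeting $\beta$ in two end segments, and let $D$ be the disk given by (2). The middle segment of $\beta$ lies outside $D$, since $\Gamma\cup\beta$ is large. Attach to $D$ a thin band in $U'$ along this segment. As $S$ is orientable, the result is an annulus $W$, and it contains $\Gamma\cup\beta$ in its interior. Each component of $\partial W$ consists of an arc of $\partial D$ and a side of the band. It remains to see that one component is essential.

If not, each of them bounds a disk in $\bar S$ with at most one puncture. If such a disk contained $W$, then it would contain $p$, and so it would lie in $S_p$ by our choice of $p$. This is impossible because $\Gamma\cup\beta$ is large. So the two disks cap off $W$, and $S$ is a sphere with at most three punctures. This contradicts \eqref{eqn:surfaces}.
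\end{proof}

\begin{lemma}\label{lem:twofingers}
Let $\alpha,\alpha'$ be fingers with large union, and let $U,U'$ be neighborhoods of $\alpha,\alpha'$ respectively. Then there is a curve $c\subset U\cup U'$ such that for all $a\in X(U)$ and $a'\in X(U')$,
\[(a,a')_c\le C_1\qquad\text{and}\qquad d(o,c)\le\max\{d(o,a),d(o,a')\}+C_1+\delta .\]
\end{lemma}
\begin{proof}
The group $\pi_1(\alpha\cup\alpha',p)$ is generated by the groups $\pi_1(\alpha\cup\beta,p)$, where $\beta$ runs over the subarcs of $\alpha'$ meeting $\alpha$ exactly in their endpoints. So some $\alpha\cup\beta$ is large. Let $c$ be the curve given by Lemma \ref{lem:topology}(3). The first inequality is Lemma \ref{lem:twoarcs}. By (H1), one of $(a,o)_c$ and $(a',o)_c$ is at most $C_1+\delta$. The second inequality follows, since $(x,o)_c\ge d(o,c)-d(o,x)$ for every curve $x$.
\end{proof}

Put $C_2=C_1+3\delta+3$ and $C_3=2C_1+\delta+3$.

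\begin{prop}\label{prop:finger}
Let $b$ be a curve and let $0\le r\le d(o,b)$. Then there is a finger $\alpha$ such that
\begin{enumerate}
\item $d(b,X(\alpha))\le1$ and $\dep(\alpha)\le r$;
\item $(a,b)_o\ge r-C_2$ for every $a\in X(\alpha)$. In particular $\dep(\alpha)\ge r-C_2$.
\end{enumerate}
\end{prop}
\begin{proof}
Choose a curve $b'$ missing $p$ with $d(b,b')\le1$, and a loop $\ell\colon[0,1]\to S_p$ disjoint from $b'$, with $\ell(0)=\ell(1)=p$. For $0\le s<1$ let $\alpha_s$ be the finger $\ell([0,s])$. Then $b'\in X(\alpha_s)$. The depth of $\alpha_s$ is non-decreasing in $s$ and vanishes for small $s$. We claim that there is an $s$ with
\begin{equation}\label{eqn:depth}
r-C_1-\delta-2\le\dep(\alpha_s)\le r .
\end{equation}

Suppose first that some $\alpha_s$ has depth greater than $r$, and let $s_0\in(0,1)$ be the infimum of such $s$. Take a disk around $\ell(s_0)$ which is so small that it misses $p$ and some parallel copy of $o$. Choose $s<s_0<s'$ so close to $s_0$ that a homeomorphism $h$ supported in this disk carries $\alpha_s$ to $\alpha_{s'}$. Since $d(o,ho)\le2$, we have
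\[\dep(\alpha_s)\le r<\dep(\alpha_{s'})\le\dep(\alpha_s)+2,\]
and \eqref{eqn:depth} holds.

Suppose now that every $\alpha_s$ has depth at most $r$. Choose $s$ so close to $1$ that the finger $\alpha'=\ell([s,1])$ misses $o$, and let $z\in X(\alpha_s)$ be closest to $o$. Apply Lemma \ref{lem:twofingers} to $\alpha_s$ and $\alpha'$, where $U$ is the complement of $z\cup b'$ and $U'$ is the complement of $o\cup b'$. The resulting curve $c$ misses $b'$, so
\[r-2\le d(o,b)-2\le d(o,c)\le \dep(\alpha_s)+C_1+\delta .\]
This proves the claim.

Let $\alpha=\alpha_s$ satisfy \eqref{eqn:depth}. Then (1) holds. If $a\in X(\alpha)$, then $d(o,[a,b'])\ge\dep(\alpha)-\delta$ by Lemma \ref{lem:convex}. Hence $(a,b)_o\ge\dep(\alpha)-2\delta-1\ge r-C_2$ by (H2).
\end{proof}

\begin{prop}\label{prop:union}
Let $\alpha_1,\dots,\alpha_k$ be fingers of depth at most $r$. Suppose that there are curves $b_i$ with $d(b_i,X(\alpha_i))\le1$ and $(b_i,b_j)_o\ge r+C_3$ for all $i\ne j$. Then $\Gamma=\alpha_1\cup\dots\cup\alpha_k$ is small, and $\dep(\Gamma)\le r+C_3$.
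\end{prop}
\begin{proof}
Choose $z_i,b_i'\in X(\alpha_i)$ with $d(o,z_i)\le r$ and $d(b_i,b'_i)\le1$. If $\Gamma$ is large, then by Lemma \ref{lem:topology}(1) so is $\alpha_i\cup\alpha_j$ for some $i\neq j$. Apply Lemma \ref{lem:twofingers} with the complements of $z_i\cup b_i'$ and $z_j\cup b_j'$ as neighborhoods. We get a curve $c$ with $(b_i',b_j')_c\le C_1$ and $d(o,c)\le r+C_1+\delta$. Hence $(b_i,b_j)_o\le r+2C_1+\delta+2<r+C_3$, a contradiction. So $\Gamma$ is small.

To bound its depth, take a loop disjoint from $o$. Starting from $p$, add the edges of this loop to $\Gamma$ in order, and stop at the first large graph $\Gamma'$. The last edge added has both endpoints on the preceding small graph. So there is a curve $z\in X(\Gamma')\subset X(\Gamma)$, by Lemma \ref{lem:topology}(3).

The part of the loop that we have traversed is a union of at most two fingers of depth zero. Thus $\Gamma'$ is a union of fingers of depth at most $r$, and by Lemma \ref{lem:topology}(1) two of them have large union. Each of these two has a neighborhood that misses $z$ and also misses some curve within distance $r$ of $o$. Lemma \ref{lem:twofingers} now gives a curve $c$ disjoint from $z$ with $d(o,c)\le r+C_1+\delta$. Therefore $d(o,z)\le r+C_3$.
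\end{proof}

\section{Families of boundary points}\label{sec:families}

This section is devoted to the following theorem, from which both of our main results will follow. The \emph{carrier} of a point of a simplicial complex is the smallest simplex containing it. Put
\[C=C_2+C_3+10\delta+5 .\]

\begin{thm}\label{thm:families}
Let $K$ be a locally finite simplicial complex. Suppose that each vertex $v$ is labeled by a point $\xi_v\in\partial X$ and a real number $R_v\ge0$, so that
\[(\xi_v,\xi_w)_o\ge R_v\quad\text{whenever $w$ is adjacent to $v$.}\]
For a simplex $\sigma$ put $R_\sigma=\max_{v\in\sigma}R_v$.
\begin{enumerate}
\item There is a continuous map $F\colon K\to\partial X$ such that for each $x\in K$, some vertex $v$ of the carrier of $x$ satisfies $(F(x),\xi_v)_o\ge R_v-C$.
\item Suppose that $K$ is finite, that $R_v\ge C$ for all $v$, and that $Q\subset\partial X$ is compact. Then $F$ can be chosen so that, in addition, $(F(x),q)_o\le2R_\sigma$ whenever $q\in Q$ and $x$ has carrier $\sigma$.
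\end{enumerate}
\end{thm}

We begin with the construction, which has three steps.

\medskip\noindent\textbf{Step 1: fingers.}
For each vertex $v$, choose a curve $b_v$ such that $(b_v,\xi_v)_o\ge R_\sigma$ for each of the finitely many simplices $\sigma$ containing $v$. Put $r_v=R_v-2\delta-C_3$, and note that $r_v\le d(o,b_v)$. If $r_v\ge0$, let $\alpha_v$ be the finger that Proposition \ref{prop:finger} provides for $b_v$ and $r_v$. Otherwise let $\alpha_v=\{p\}$.

For a simplex $\sigma$ put $\Gamma_\sigma=\bigcup_{v\in\sigma}\alpha_v$. Let $u\in\sigma$ be a vertex with $R_u=R_\sigma$. For $v,w\in\sigma$, applying (H1) to $b_v,\xi_v,\xi_u,\xi_w,b_w$ gives
\[(b_v,b_w)_o\ge R_u-2\delta=r_u+C_3 .\]
Apply Proposition \ref{prop:union}, with $r=r_u$, to the fingers $\alpha_v$ with $v\in\sigma$ and $r_v\ge0$. It shows that $\Gamma_\sigma$ is small and has depth at most $R_\sigma$. This also holds if there are no such fingers, since then $\Gamma_\sigma=\{p\}$. Choose a curve
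\[z_\sigma\in X(\Gamma_\sigma)\qquad\text{with}\qquad M_\sigma:=d(o,z_\sigma)\le R_\sigma .\]

\medskip\noindent\textbf{Step 2: nested disks.}
For each simplex $\tau$ we choose a disk $D_\tau$ with a collar $A_\tau$ such that
\begin{equation}\label{eqn:nested}
\Gamma_\tau\subset\operatorname{int}D_\tau,\qquad z_\tau\cap(D_\tau\cup A_\tau)=\emptyset,\qquad D_\tau\cup A_\tau\subset\operatorname{int}D_\sigma\ \text{ for all }\sigma\supsetneq\tau .
\end{equation}
We do this by induction on the number of simplices containing $\tau$, which is finite. Thus the disks $D_\sigma$ with $\sigma\supsetneq\tau$ have already been chosen, and their interiors contain $\Gamma_\tau$. Take a regular neighborhood $N$ of $\Gamma_\tau$ which lies in all these interiors and misses $z_\tau$. Let $D\supset N$ be the disk given by Lemma \ref{lem:topology}(2). The circle $\partial D$ bounds a disk in each $\operatorname{int}D_\sigma$, and by uniqueness this disk is $D$. The curve $z_\tau$ misses $\partial D$ and is not contained in $D$, so it misses $D$. Now split $D$ into a slightly smaller disk $D_\tau$ and a thin collar $A_\tau$.

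\medskip\noindent\textbf{Step 3: folding.}
Let $x_\tau\in[0,1]$ be the coordinate of $x\in K$ at the barycenter of $\tau$, with respect to the barycentric subdivision of $K$. Given positive numbers $N_\tau$ and a point $\eta\in\partial X$, we define
\[h_x=\prod_{\tau\,:\,x_\tau>0}\varphi_{A_\tau}^{N_\tau x_\tau},\qquad F(x)=h_x\eta .\]
The simplices with $x_\tau>0$ form a chain, whose largest member is the carrier $\sigma$ of $x$. By \eqref{eqn:nested} the annuli belonging to a chain are pairwise disjoint, so the factors commute. The homeomorphism $h_x$ varies continuously on each closed simplex of the subdivision. Hence $F$ is continuous, by Lemma \ref{lem:basic}.

For each $x$, with carrier $\sigma$, fix a face $\tau$ of $\sigma$ with $x_\tau\ge1/(\dim\sigma+1)$, and call it the \emph{dominant face}. By \eqref{eqn:nested} we have the following.
\begin{itemize}
\item $h_x$ fixes $z_\sigma$ and preserves $D_\tau$.
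\item On $A_\tau$, the map $h_x$ agrees with $\varphi_{A_\tau}^t$ for some $t\ge N_\tau/(\dim\sigma+1)$.
\end{itemize}

It remains to choose $\eta$ and then the numbers $N_\tau$. We will impose finitely many lower bounds on each $N_\tau$, and none of them will involve the other numbers $N_{\tau'}$.

\begin{proof}[Proof of Theorem \ref{thm:families}]
(1) Let $\eta\in\partial X$ be arbitrary. For each simplex $\sigma$ choose a curve $y_\sigma$ with $(y_\sigma,\eta)_{z_\sigma}\ge M_\sigma+R_\sigma$. Let $x$ have carrier $\sigma$ and dominant face $\tau$. Since $h_x$ fixes $z_\sigma$,
\[(h_x\eta,h_xy_\sigma)_o\ge R_\sigma\qquad\text{and}\qquad d(o,h_xy_\sigma)\le M_\sigma+d(z_\sigma,y_\sigma).\]
The last bound depends only on $\sigma$, and each $\tau$ is a face of finitely many $\sigma$. So by Lemma \ref{lem:trap} we may take $N_\tau$ so large that, for every $x$ with dominant face $\tau$, the geodesic $[o,h_xy_\sigma]$ contains a vertex $a\in X(D_\tau)$.

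Let $v$ be a vertex of $\tau$. If $r_v<0$ then $R_v-C<0$, and there is nothing to prove. Otherwise, since $a\in X(\alpha_v)$, Proposition \ref{prop:finger} gives
\[(h_xy_\sigma,a)_o=d(o,a)\ge(a,b_v)_o\ge r_v-C_2 .\]
Applying (H1) to $h_x\eta,\ h_xy_\sigma,\ a,\ b_v,\ \xi_v$, we obtain
\[(F(x),\xi_v)_o\ge r_v-C_2-2\delta\ge R_v-C .\]

(2) We first choose $\eta$ so that
\begin{equation}\label{eqn:eta}
(o,\eta)_{z_\sigma}\ge M_\sigma-\delta-2\qquad\text{for all }\sigma .
\end{equation}
Take any $\eta_0\in\partial X$ and a curve $y$ with $(y,\eta_0)_o\ge2\max_\sigma M_\sigma$. Let $\psi=\varphi_A^t$, where $A$ is an annulus with core $o$. The distances $d(z_\sigma,\psi y)$ are bounded independently of $t$. So for large $t$, Lemma \ref{lem:trap} shows that each of the finitely many geodesics $[z_\sigma,\psi y]$ passes within distance $2$ of $o$. Then
\[(o,\psi y)_{z_\sigma}=M_\sigma-(z_\sigma,\psi y)_o\ge M_\sigma-2\qquad\text{and}\qquad(\psi y,\psi\eta_0)_{z_\sigma}\ge M_\sigma .\]
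By (H1), the point $\eta=\psi\eta_0$ satisfies \eqref{eqn:eta}.

Next we claim that for each $\sigma$ there is a finite set $E_\sigma$ of curves, all at distance $M_\sigma$ from $z_\sigma$, such that
\begin{equation}\label{eqn:net}
\text{for every $q\in Q$ there is $c\in E_\sigma$ with }(q,c)_{z_\sigma}\ge M_\sigma-2\delta .
\end{equation}
Indeed, given $q_0\in Q$, choose a curve $y_0$ with $(q_0,y_0)_{z_\sigma}\ge M_\sigma$, and let $c\in[z_\sigma,y_0]$ have distance $M_\sigma$ from $z_\sigma$. By (H1), this $c$ works for all $q$ with $(q,q_0)_{z_\sigma}\ge M_\sigma$. These $q$ form a neighborhood of $q_0$, so the claim follows by compactness.

Take the numbers $N_\tau$ large enough for (1) to hold with this $\eta$. By Lemma \ref{lem:trap} we may enlarge them so that the following also holds: if $x$ has carrier $\sigma$ and dominant face $\tau$, then every path of length at most $8\delta+4$ from a curve in $E_\sigma$ to $h_xo$ meets $X(D_\tau)$.

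Fix such an $x$ and a point $q\in Q$, and write $z=z_\sigma$ and $M=M_\sigma$. Suppose that $(h_x\eta,q)_z\ge M$, and let $c$ be as in \eqref{eqn:net}. Since $h_x$ fixes $z$, \eqref{eqn:eta} gives $(h_xo,h_x\eta)_z\ge M-\delta-2$. Applying (H1) to $h_xo,\ h_x\eta,\ q,\ c$, we get
\[(h_xo,c)_z\ge M-4\delta-2 .\]
Both $h_xo$ and $c$ have distance $M$ from $z$, so $d(h_xo,c)\le8\delta+4$. Hence $[c,h_xo]$ meets $X(D_\tau)$. As $h_x$ preserves $D_\tau$, this shows that
\[\dep(D_\tau)=d(h_xo,X(D_\tau))\le8\delta+4 .\]
On the other hand, for a vertex $v$ of $\tau$ the assumption $R_v\ge C$ gives
\[\dep(D_\tau)\ge\dep(\alpha_v)\ge r_v-C_2\ge8\delta+5 .\]
This contradiction shows that $(F(x),q)_z<M$. Therefore $(F(x),q)_o<2M\le2R_\sigma$.
\end{proof}

\section{Extending maps to the boundary}\label{sec:extension}

We now prove Theorem \ref{thm:extension}. The argument is Dugundji's proof of his extension theorem \cite{Dug}, with Theorem \ref{thm:families} in place of convex combinations.

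\begin{proof}[Proof of Theorem \ref{thm:extension}]
We may assume that $f$ is not constant, so that
\[R_*=\inf\{(f(y),f(y'))_o: y,y'\in Y\}\]
is finite. Fix a metric on $Z$, and cover $Z\setminus Y$ by the open balls with center $x\in Z\setminus Y$ and radius $\dist(x,Y)/3$. Every open cover of a separable metrizable space has an open refinement in which each member meets only finitely many others \cite[Section 5.3]{Eng}. Let $\{U_v\}$ be such a refinement, with non-empty members. Its nerve $K$ is locally finite, and $m_v=\dist(U_v,Y)$ satisfies $m_v>0$ and $\diam U_v\le m_v$. A partition of unity gives a continuous map $\kappa\colon Z\setminus Y\to K$ such that $x\in U_v$ for each vertex $v$ of the carrier of $\kappa(x)$.

Choose $y_v\in Y$ with $\dist(y_v,U_v)\le2m_v$, and put
\[\xi_v=f(y_v),\qquad R_v=\min\Big(\{R_*+1/m_v\}\cup\{(\xi_v,\xi_w)_o: w\text{ adjacent to }v\}\Big).\]
Let $F$ be given by Theorem \ref{thm:families}(1). Define $\bar f=f$ on $Y$ and $\bar f=F\circ\kappa$ on $Z\setminus Y$.

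We must check continuity at a point $y\in Y$. Let $x\in Z\setminus Y$ be at distance $s$ from $y$. There is a vertex $v$ with
\[x\in U_v\qquad\text{and}\qquad(\bar f(x),\xi_v)_o\ge R_v-C .\]
Then $m_v\le s$, so $U_v$ lies within $2s$ of $y$. If $w$ is equal or adjacent to $v$, it follows that $m_w\le2s$, that $U_w$ lies within $4s$ of $y$, and that $y_w$ lies within $8s$ of $y$. So as $s\to0$, all these points $\xi_w$ tend to $f(y)$, uniformly in $w$, and $1/m_v\to\infty$. Hence $R_v\to\infty$ and $\bar f(x)\to f(y)$.

Finally, $R_v\ge R_*$ for all $v$. By \eqref{eqn:visual}, every point of $\bar f(Z)$ lies within $\lambda e^{-\epsilon(R_*-C)}$ of $f(Y)$, while $\diam f(Y)\ge\lambda^{-1}e^{-\epsilon R_*}$. So we may take $L=1+2\lambda^2e^{\epsilon C}$.
\end{proof}

\section{Discrete approximation}\label{sec:discrete}

In this section we verify the remaining hypothesis of Theorem \ref{thm:torunczyk} and finish the proof of Theorem \ref{thm:main}.

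\begin{prop}\label{prop:discrete}
Let $\mathcal U$ be an open cover of $\partial X$. Every continuous map $f\colon\bigsqcup_{k\ge1}I^k\to\partial X$ is $\mathcal U$-close to a continuous map $F$ for which $\{F(I^k)\}_{k\ge1}$ is discrete.
\end{prop}
\begin{proof}
Put
\[\mu(\xi)=\tfrac12\sup_{U\in\mathcal U}\min\{1,d_\infty(\xi,\partial X\setminus U)\},\qquad R(\xi)=C+\frac1\epsilon\log\frac{4\lambda}{\mu(\xi)} .\]
The function $\mu$ is positive and $1$-Lipschitz, and the ball of radius $\mu(\xi)$ about $\xi$ lies in a member of $\mathcal U$. The function $R$ is continuous and $R\ge C$. By \eqref{eqn:visual}, the inequality $(\zeta,\xi)_o\ge R(\xi)-C$ implies $d_\infty(\zeta,\xi)\le\mu(\xi)/4$.

We define $F$ on $I^k$ by induction on $k$. Triangulate $I^k$ so finely that any two points $x,x'$ of a common simplex satisfy
\[(f(x),f(x'))_o\ge\max_{I^k}R\circ f,\qquad d_\infty(f(x),f(x'))\le\tfrac14\mu(f(x)),\qquad R(f(x'))\le R(f(x))+1 .\]
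Define $F$ on $I^k$ by Theorem \ref{thm:families}(2), with $\xi_v=f(v)$, $R_v=R(f(v))$ and $Q=\bigcup_{j<k}F(I^j)$.

Let $x\in I^k$. For a suitable vertex $v$ of its carrier,
\[d_\infty(F(x),f(x))\le\tfrac14\mu(f(v))+\tfrac14\mu(f(x))\le\tfrac9{16}\mu(f(x)).\]
So $F$ is $\mathcal U$-close to $f$. It also follows that $\mu(F(x))\le2\mu(f(x))$, and thus $R(f(x))\le R(F(x))+\epsilon^{-1}\log2$. Hence for $j<k$ and $q\in F(I^j)$,
\begin{equation}\label{eqn:apart}
(F(x),q)_o\le2R(f(x))+2\le2R(F(x))+2\epsilon^{-1}\log2+2 .
\end{equation}

Suppose that every neighborhood of some point $\zeta$ meets $F(I^k)$ for two different values of $k$. Then there are sequences $F(x_i)\to\zeta$ and $q_i\to\zeta$ to which \eqref{eqn:apart} applies. Along them the left side tends to infinity, while the right side stays bounded because $R$ is continuous at $\zeta$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
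The space $\partial X$ is complete in a visual metric, and it is non-empty and separable by Lemma \ref{lem:basic}. By Theorem \ref{thm:extension} it is a retract of every separable metrizable space containing it as a closed subset, so it is an absolute retract. Now apply Proposition \ref{prop:discrete} and Theorem \ref{thm:torunczyk}.
\end{proof}

\section{Open questions}\label{sec:open}

Our arguments leave the following questions unanswered.
\begin{enumerate}
\item Does Theorem \ref{thm:main} hold for non-orientable surfaces? We used orientability in Lemma \ref{lem:topology}(3), and whenever we took a parallel copy of a curve.
\item The topology of $\partial\Cd(S)$ forgets the surface. How much of $S$ is remembered by the quasisymmetry class of a visual metric?
\item If $Z$ is a cube and $f$ is H\"older, can the extension in Theorem \ref{thm:extension} be made H\"older?
\end{enumerate}

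\section{Appendix: hyperbolicity in the presence of punctures}\label{sec:appendix}

Here we prove the following statement, which is due to Bowden--Hensel--Webb \cite{BHW} when $S$ is closed.

\begin{thm}\label{thm:hyperbolic}
For every surface $S$ as in \eqref{eqn:surfaces}, the graph $X=\Cd(S)$ is hyperbolic.
\end{thm}

The proof adapts the unicorn and bicorn arguments of Hensel--Przytycki--Webb \cite{HPW} and Przytycki--Sisto \cite{PS}. From the preceding sections it uses only the connectedness of $X$, the existence of loops, and Lemma \ref{lem:topology}. None of these relies on hyperbolicity. We apply the following criterion.

\begin{thm}[Masur--Schleimer \cite{MS}, Bowditch {\cite[Proposition 3.1]{Bow}}]\label{thm:guess}
Let $G$ be a connected graph. Suppose that there are a constant $H$ and, for all vertices $a,b$, connected subgraphs $P(a,b)$ containing $a$ and $b$, such that
\begin{itemize}
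\item $P(a,b)$ lies in the $H$-neighborhood of $P(a,c)\cup P(c,b)$ for every vertex $c$, and
\item $P(a,b)$ has diameter at most $H$ in $G$ whenever $d(a,b)\le1$.
\end{itemize}
Then $G$ is hyperbolic.
\end{thm}

\begin{lemma}\label{lem:edges}
If $\Gamma$ is a large graph, then $X(\Gamma)$ has diameter at most $2$. Moreover, there is a constant $B$ with the following property. Let $\Gamma$ be a small subcomplex of a based graph, and let $e_1,e_2$ be edges of that graph such that $\Gamma\cup e_1$ and $\Gamma\cup e_2$ are large based graphs. Then $X(\Gamma\cup e_1)$ and $X(\Gamma\cup e_2)$ are non-empty, and the distance between them is at most $B$.
\end{lemma}
\begin{proof}
Let $\Gamma$ be large. Then the union of a spanning tree with some single edge is large. By Lemma \ref{lem:topology}(3), every neighborhood of $\Gamma$ contains a curve. So any two curves in $X(\Gamma)$ have a common neighbor.

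For the second statement, choose one disk $D\supset\Gamma$ as in the proof of Lemma \ref{lem:topology}(3) for both edges. That proof shows that the sets $X(D\cup e_i)\subset X(\Gamma\cup e_i)$ are non-empty. The set $D\cup e_1\cup e_2$ is a disk with one or two disjoint arcs attached. By the classification of surfaces, there are finitely many such configurations up to homeomorphisms of $S$. As $X$ is connected, the distance between $X(D\cup e_1)$ and $X(D\cup e_2)$ is uniformly bounded.
\end{proof}

Fix for each loop a parameterization by $[0,1]$, starting and ending at $p$. For loops $\ell$ and $\ell'$, let $\LL(\ell,\ell')$ be the union of the sets $X(\Gamma)$ over all large graphs of the form $\Gamma=\ell([0,s])\cup\ell'([0,t])$. It contains $X(\ell)$ and $X(\ell')$, which are non-empty by Lemma \ref{lem:topology}(3).

\begin{lemma}\label{lem:slim}
Let $\ell,\ell',\ell''$ be loops.
\begin{enumerate}
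\item Any two curves in $\LL(\ell,\ell')$ are joined by a sequence in $\LL(\ell,\ell')$ with steps of length at most $B+2$.
\item $\LL(\ell,\ell')$ lies in the $(B+2)$-neighborhood of $\LL(\ell,\ell'')\cup\LL(\ell'',\ell')$.
\end{enumerate}
\end{lemma}
\begin{proof}
Subdivide the union of the three loops. Let $\Gamma(i,j,k)$ be the based graph formed by the first $i$ edges of $\ell$, the first $j$ edges of $\ell'$ and the first $k$ edges of $\ell''$. Call $(i,j)$ \emph{minimal} if it is minimal, in the product order, among the pairs for which $\Gamma(i,j,0)$ is large. Every graph $\ell([0,s])\cup\ell'([0,t])$ deformation retracts to a subgraph of the form $\Gamma(i,j,0)$. So $\LL(\ell,\ell')$ is the union of the sets $X(\Gamma(i,j,0))$ over the minimal pairs. By Lemma \ref{lem:edges}, each of these sets is non-empty and has diameter at most $2$.

(1) List the minimal pairs with the first coordinate increasing, and hence the second decreasing. If $(i,j)$ and $(i',j')$ are consecutive, then $\Gamma(i'-1,j-1,0)$ is small. Adding one edge to it gives $\Gamma(i'-1,j,0)\supset\Gamma(i,j,0)$, and adding one edge to it gives $\Gamma(i',j-1,0)\supset\Gamma(i',j',0)$. By Lemma \ref{lem:edges}, the sets $X(\Gamma(i,j,0))$ and $X(\Gamma(i',j',0))$ are at distance at most $B$.

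(2) Let $(i,j)$ be minimal. By symmetry we may assume that $i>0$. Let $k\ge1$ be least such that $\Gamma(i-1,j,k)$ is large. Apply Lemma \ref{lem:edges} to the small graph $\Gamma(i-1,j,k-1)$. It shows that the subset $X(\Gamma(i,j,k-1))$ of $X(\Gamma(i,j,0))$ is at distance at most $B$ from $X(\Gamma(i-1,j,k))$. Since $\Gamma(i-1,j,0)$ is small, Lemma \ref{lem:topology}(1) implies that $\Gamma(i-1,0,k)$ or $\Gamma(0,j,k)$ is large. Hence $X(\Gamma(i-1,j,k))\subset\LL(\ell,\ell'')\cup\LL(\ell'',\ell')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hyperbolic}]
For each curve $a$, choose a curve $a'$ missing $p$ with $d(a,a')\le1$, and a loop $\ell_a$ disjoint from $a'$. Let $P(a,b)$ be the subgraph spanned by the $(B+2)$-neighborhood of $\LL(\ell_a,\ell_b)$. It contains $a$ and $b$. By Lemma \ref{lem:slim} it is connected and satisfies the first condition of Theorem \ref{thm:guess}.

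Call two loops $\ell,\ell'$ \emph{related} if they miss a common curve, or if they meet only at $p$. In the first case $\LL(\ell,\ell')$ lies within distance $2$ of that curve, by Lemma \ref{lem:edges}. In the second case $\LL(\ell,\ell')=X(\ell)\cup X(\ell')$. So in both cases the diameter of $\LL(\ell,\ell')$ is at most $B+6$.

Suppose that $d(a,b)\le1$. Move $a\cup b$ off $p$, if necessary, by a homeomorphism supported in a small disk that misses $a'\cup b'$. This gives a path of length at most three from $a'$ to $b'$ through curves missing $p$. If two consecutive curves on this path are disjoint, then some loop misses both. If they cross once, then $S_p$ is a torus, and the two curves have parallel copies which are loops meeting only at $p$. So there are loops $\ell_a=\ell_0,\ell_1,\dots,\ell_m=\ell_b$, with $m\le7$, in which consecutive loops are related.

By Lemma \ref{lem:slim}(2), $\LL(\ell_a,\ell_b)$ lies within distance $7(B+2)$ of the union of the sets $\LL(\ell_i,\ell_{i+1})$. Consecutive sets in this union intersect, so the union has diameter at most $7(B+6)$. This verifies the second condition of Theorem \ref{thm:guess}.
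\end{proof}

\end{document}
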